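\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx,a4wide,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{Quest}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\spin}{\mathfrak{s}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CSD}{\mathcal{L}}
\newcommand{\HMt}{\widecheck{\mathit{HM}}}
\newcommand{\HMb}{\overline{\mathit{HM}}}
\newcommand{\HMred}{\mathit{HM}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\etas}{\eta_{\mathrm{sign}}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\ZZ}{\mathbb{Z}}

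\begin{document}

\title[Sharp growth of Fr\o yshov invariants]{Sharp growth of Fr\o yshov invariants of hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fr\o yshov invariants of a hyperbolic rational homology sphere with volume at most $V$ and injectivity radius at least $\varepsilon$ are bounded by $CV(1+\varepsilon^{-1/2})$, for an effective absolute constant $C$. This answers a question of Lin and Lipnowski; earlier bounds applied to minimal $L$-spaces, or required a spectral gap on coexact $1$-forms. We also construct examples showing that the bound is optimal up to the constant, in both variables simultaneously, when $V$ is large and $\varepsilon$ is small. The upper bound follows from an explicit inequality in terms of the complex length spectrum. The same inequality controls the $U$-torsion in monopole Floer homology, and we use it to answer a question of Lin about the homology cobordism group.
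\end{abstract}
\maketitle

\section*{Introduction}

By Mostow rigidity, the volume and the length spectrum of a closed hyperbolic three-manifold are topological invariants, and one would like to know how they constrain its Floer homology. This paper addresses the problem for the Fr\o yshov invariants $h(Y,\spin)\in\mathbb{Q}$ of a rational homology sphere $Y$ with a spin$^c$ structure $\spin$ (see \cite{Fro} and \cite[Chapter 39]{KM}). They are the monopole counterparts of the correction terms $d=-2h$ of \cite{OSgr}.

Only finitely many hyperbolic rational homology spheres satisfy $\vol(Y)\leq V$ and $\inj(Y)\geq\varepsilon$, so their Fr\o yshov invariants are bounded. The first half of the following was asked by Lin and Lipnowski \cite[Question 1]{LL}.

\begin{Quest}
Is there an effective bound on $|h(Y,\spin)|$ in terms of $V$ and $\varepsilon$ alone? If so, what is the correct order of growth?
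\end{Quest}

Two partial answers are known. In \cite{LL}, an effective bound is proved for \emph{minimal} hyperbolic $L$-spaces, those for which small perturbations of the Seiberg-Witten equations have no irreducible solutions; for $V=6.5$ and $\varepsilon=0.15$ it reads $|h|\leq 67658$. Lin \cite{Lin} later allowed irreducible solutions. His bound depends in addition on a lower bound for the first eigenvalue $\lambda_1^*$ of the Laplacian on coexact $1$-forms, and it comes from a spectral flow estimate which is doubly exponential in $V$. Our first result needs neither hypothesis.

\begin{mainthm}\label{thm1}
There is an effectively computable absolute constant $C$ such that every hyperbolic rational homology sphere $Y$ with $\vol(Y)\leq V$ and $\inj(Y)\geq\varepsilon$ satisfies
\begin{equation*}
|h(Y,\spin)|\leq CV\left(1+\frac{1}{\sqrt{\varepsilon}}\right)
\qquad\text{and}\qquad
|h(Y,\spin)|\leq V\left(136+\frac{3.11}{\varepsilon^{3}}+\frac{0.15}{\varepsilon^{4}}\right)+1
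\end{equation*}
for all spin$^c$ structures $\spin$. In particular, $|h(Y,\spin)|\leq 8801$ if $\vol(Y)\leq6.5$ and $\inj(Y)\geq0.15$.
\end{mainthm}

The last statement covers every rational homology sphere in the Hodgson-Weeks census. The second result shows that the first inequality has the correct order.

\begin{mainthm}\label{thm2}
There are constants $c,V_0,\varepsilon_0>0$ with the following property. For all $V\geq V_0$ and $0<\varepsilon\leq\varepsilon_0$, there is a hyperbolic rational homology sphere $Y$ with $\vol(Y)<V$ and $\inj(Y)>\varepsilon$, and a spin structure $\spin$ on $Y$, such that
\begin{equation*}
|h(Y,\spin)|\geq \frac{cV}{\sqrt{\varepsilon}}.
\end{equation*}
\end{mainthm}

\begin{remark}
We have not tried to optimize the numerical constants. We also do not know whether linear growth in $V$ is attained when $\varepsilon$ is large; this is the range left open by Theorem \ref{thm2}.
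\end{remark}

Theorem \ref{thm1} is deduced from an inequality involving closed geodesics. For a non-trivial conjugacy class $[\gamma]$ in $\pi_1(Y)$, let $\ell(\gamma)+i\theta(\gamma)$ be its complex length, let $\gamma_0$ be the primitive element of which $\gamma$ is a positive power, and put
\begin{equation*}
\delta(\gamma)^2=2\cosh\ell(\gamma)-2\cos\theta(\gamma)=4\sinh^2\frac{\ell(\gamma)}{2}+4\sin^2\frac{\theta(\gamma)}{2}.
\end{equation*}
For $\nu>1$ we consider the convergent sums
\begin{equation*}
Z_0(\nu)=\sum_{[\gamma]\neq1}\frac{\ell(\gamma_0)}{\delta(\gamma)^2}\,e^{-\nu\ell(\gamma)},\qquad
Z_1(\nu)=\sum_{[\gamma]\neq1}\frac{\ell(\gamma_0)}{\delta(\gamma)^2}\cdot\frac{|\sin(\theta(\gamma)/2)|}{\ell(\gamma)}\,e^{-\nu\ell(\gamma)},
\end{equation*}
and we define
\begin{equation*}
\kappa(Y)=136\,\vol(Y)+4Z_0(3)+24Z_0(5)+3Z_1(5)+1.
\end{equation*}
Let $t(Y,\spin)$ be the least $N\geq 0$ such that $U^N$ annihilates the reduced group $\HMred_*(Y,\spin)$.

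\begin{mainthm}\label{thm3}
For every hyperbolic rational homology sphere $Y$ and every spin$^c$ structure $\spin$,
\begin{equation*}
|h(Y,\spin)|\leq\kappa(Y)\qquad\text{and}\qquad t(Y,\spin)\leq2\kappa(Y).
\end{equation*}
\end{mainthm}

We will show that $\kappa(Y)\leq\kappa_{V,\varepsilon}$, where $\kappa_{V,\varepsilon}$ is the smaller of the two bounds in Theorem \ref{thm1}. The estimate on $t$ has an application to homology cobordism. Let $\Theta_{V,\varepsilon}$ be the subgroup of the homology cobordism group generated by the hyperbolic integral homology spheres with volume at most $V$ and injectivity radius at least $\varepsilon$. Lin \cite[Question 2]{Lin} asked for an explicit homology sphere outside of $\Theta_{V,\varepsilon}$, and found one outside of the subgroup obtained by also imposing a lower bound on $\lambda_1^*$. Combining his argument with Theorem \ref{thm3} answers the original question.

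\begin{maincor}\label{cor4}
The Brieskorn sphere $\Sigma(2,8n-1,16n-1)$ does not belong to $\Theta_{V,\varepsilon}$ if $n>4\kappa_{V,\varepsilon}+2$. For $\varepsilon=0.15$, it suffices to take $n>5416V+6$.
\end{maincor}

Let us explain how the spectral gap is avoided. The approach of \cite{Lin} is to bound the grading of every irreducible solution, and this is where $\lambda_1^*$ enters. We do not attempt to do so. The index theorem gives instead
\begin{equation*}
\gr(\fa)=-\frac{\CSD(\fa)}{2\pi^2}+\text{error},
\end{equation*}
where $\CSD$ is the Chern-Simons-Dirac functional, normalized to vanish at the reducible solution. The error consists of eta invariants and a count of small eigenvalues, and it can be estimated using only the curvature of the connection. We have no control on $\CSD(\fa)$, but the \emph{sign} in front of it is favorable. A solution of very large degree has $\CSD<0$, so it cannot flow to the reducible; a solution of very negative degree has $\CSD>0$, so the reducible cannot flow to it. Such solutions do not affect $h$.

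The comparison between gradings and the Chern-Simons functional is familiar from Taubes' proof of the Weinstein conjecture \cite{Tau}; for its formulation with eta invariants see also \cite{CGS}. Linear bounds for eta invariants in bounded geometry go back to Cheeger and Gromov \cite{CG} and Ramachandran \cite{Ram}. We need a version with explicit constants and sharp dependence on the injectivity radius. For the odd signature operator we use a formula of \cite{LL}. Our Dirac operators are coupled to connections which are not flat, so the Selberg trace formula does not apply to them. We replace it with an expansion of the resolvent in radial gauge, an idea taken from gauge invariant magnetic perturbation theory \cite{Nen}.

\medskip
\textit{Plan of the paper.} Section \ref{background} recalls what we need from monopole Floer homology, and Section \ref{floer} reduces Theorem \ref{thm3} to spectral estimates. These are proved in Sections \ref{green} and \ref{dirac}. In Section \ref{bounds} we deduce Theorems \ref{thm3} and \ref{thm1} and Corollary \ref{cor4}. The examples of Theorem \ref{thm2} are constructed in Section \ref{examples}.

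\section{Background on monopole Floer homology}\label{background}

We follow the conventions of \cite{KM}, with coefficients in an arbitrary fixed field. Throughout, $Y$ is a closed oriented Riemannian rational homology sphere, and $\spin$ is a spin$^c$ structure with spinor bundle $S$ and Clifford multiplication $\rho$.

\subsection{The equations and their linearization}
Fix a spin$^c$ connection $B_0$ which is flat on the determinant line, and write any other as $B=B_0+b$ with $b\in i\Omega^1$. The Chern-Simons-Dirac functional
\begin{equation*}
\CSD(B,\Psi)=-\frac12\int_Yb\wedge db+\frac12\int_Y\langle D_B\Psi,\Psi\rangle
\end{equation*}
is gauge invariant, and its critical points are the solutions of
\begin{equation}\label{SW}
\ast db+\rho^{-1}(\Psi\Psi^*)_0=0,\qquad D_B\Psi=0.
\end{equation}
If $Y$ is hyperbolic, its scalar curvature is $-6$, and the Weitzenb\"ock formula together with the maximum principle \cite[Section 4.6]{KM} gives
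\begin{equation}\label{apriori}
|\Psi|^2\leq3,\qquad |db|=\tfrac12|\Psi|^2\leq\tfrac32
\end{equation}
for every solution.

Consider the self-adjoint operator
\begin{equation*}
\mathcal{A}_B=\begin{pmatrix}0&-d^*&0\\-d&\ast d&0\\0&0&D_B\end{pmatrix}
\end{equation*}
on $i\Omega^0\oplus i\Omega^1\oplus\Gamma(S)$, regarded as the sections of a real bundle of rank $8$. The extended Hessian of $\CSD$ at $(B,\Psi)$ is the sum of $\mathcal{A}_B$ and an off-diagonal term, whose two blocks are $(\xi,\beta)\mapsto\xi\Psi+\rho(\beta)\Psi$ and its adjoint \cite[Section 12.3]{KM}. Since $|\xi\Psi+\rho(\beta)\Psi|^2=(|\xi|^2+|\beta|^2)|\Psi|^2$, the off-diagonal term has norm $\|\Psi\|_\infty$ on $L^2$.

\subsection{The chain complex}
Floer homology is defined using a perturbed functional $\CSD_\q$, where $\q$ is an admissible element of a Banach space of tame perturbations. Admissible perturbations are dense. If $\q_n\to0$, then any sequence of critical points of the $\CSD_{\q_n}$ subconverges, modulo gauge, to a solution of \eqref{SW} \cite[Section 11.6]{KM}.

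For small $\q$ there is a unique reducible critical point, close to $(B_0,0)$, and we normalize $\CSD_\q$ to vanish there. In the blown-up configuration space it gives rise to critical points $\fa_k$, $k\in\ZZ$, which are boundary-stable for $k\geq0$ and boundary-unstable for $k<0$. For $k\geq0$ the absolute grading satisfies $\gr(\fa_k)=\gr(\fa_0)+2k$. Let $C^o$, $C^s$ and $C^u$ be spanned by the irreducible, boundary-stable and boundary-unstable critical points. The complex $C^s\oplus C^u$ computing $\HMb_*(Y,\spin)$ has zero differential, by parity. The formulas of \cite[Chapter 22]{KM} for the complex $C^o\oplus C^s$ computing $\HMt_*(Y,\spin)$, and for the chain map $i\colon C^s\oplus C^u\to C^o\oplus C^s$, therefore reduce to
\begin{equation}\label{complex}
\check\partial=\begin{pmatrix}\partial^o_o&0\\ \partial^o_s&0\end{pmatrix},\qquad
i=\begin{pmatrix}0&-\partial^u_o\\1&-\partial^u_s\end{pmatrix}.
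\end{equation}
The action of $U$ is induced by a chain map of degree $-2$ \cite[Section 25.3]{KM}; call its component from $C^o$ to $C^o$ by the name $\mathsf{u}$. The operators $\partial^o_o,\partial^o_s,\partial^u_o,\partial^u_s$ and $\mathsf{u}$ all count downward gradient trajectories. Hence, if $\mathfrak{b}$ appears in the image of $\fa$ under one of them, then $\CSD_\q(\fa)\geq\CSD_\q(\mathfrak{b})$.

By definition, $-2h(Y,\spin)$ is the least degree of a non-zero element in the image of $i_*$, and the reduced group $\HMred_*(Y,\spin)$ is isomorphic to the cokernel of $i_*$.

Finally, let $(X,\spin_X)$ be a compact connected spin$^c$ four-manifold with boundary $(Y,\spin)$, and with a product metric near the boundary. The absolute grading is given by
\begin{equation}\label{absgr}
\gr(\fa)=-\gr(X,\fa)+\frac{c_1(\spin_X)^2-2\chi(X)-3\sigma(X)-2}{4},
\end{equation}
where $\gr(X,\fa)$ is the expected dimension of the moduli space of solutions on $X$, with a cylindrical end attached, which are asymptotic to $\fa$; see \cite[Section 28.3]{KM} and \cite[Section 1.3]{LL}.

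\section{Bounds on Fr\o yshov invariants in terms of eta invariants}\label{floer}

In this section the metric is arbitrary. Let $\etas$ and $\eta(D_B)$ be the eta invariants \cite{APS} of the odd signature operator and of the complex operator $D_B$. For a solution $(B,\Psi)$ of \eqref{SW}, possibly reducible, let $N(B,\Psi)$ be the number of eigenvalues of $\mathcal{A}_B$ of absolute value at most $\|\Psi\|_\infty$, counted with multiplicity, and put
\begin{equation*}
E(B,\Psi)=N(B,\Psi)+|\eta(D_B)|+\tfrac14|\etas|+\tfrac12.
\end{equation*}

\begin{prop}\label{floerbound}
Suppose that $E(B,\Psi)<K$ for every solution of \eqref{SW}. Then
\begin{equation*}
|h(Y,\spin)|\leq\frac{K+1}{2}\qquad\text{and}\qquad t(Y,\spin)\leq K+1.
\end{equation*}
\end{prop}

The proof rests on the following comparison between the grading and the functional.

\begin{lemma}\label{gradingaction}
Under the same assumption, for all sufficiently small admissible $\q$ we have
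\begin{equation}\label{key}
\left|\gr(\fa)+\frac{\CSD_\q(\fa)}{2\pi^2}\right|<K
\end{equation}
for every irreducible critical point $\fa$, and for $\fa=\fa_0$.
\end{lemma}

\begin{proof}
Otherwise there are admissible perturbations $\q_n\to0$ and critical points $\mathfrak{c}_n$ violating \eqref{key}. We may assume that the underlying configurations converge to a solution $(B,\Psi)$ of \eqref{SW}, so that $\CSD_{\q_n}(\mathfrak{c}_n)\to\CSD(B,\Psi)$. It suffices to prove that for large $n$
\begin{equation}\label{limit}
\left|\gr(\mathfrak{c}_n)+\frac{\CSD(B,\Psi)}{2\pi^2}\right|\leq E(B,\Psi).
\end{equation}

Extend $B$ to a spin$^c$ connection $A$ on $X$ which is a product near the boundary. For a bounded symmetric operator $Q$ with $\mathcal{A}_B+Q$ invertible, let $\ind(Q)$ be the real index of $(d^*+d^+)\oplus D_A^+$ on $X$ with the spectral boundary condition defined by $\mathcal{A}_B+Q$. The change in $\ind(Q)$ along a path is a spectral flow \cite[Chapters 14 and 17]{KM}. In particular, $\ind(Q)$ is monotone in $Q$.

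Choose $\Lambda>\|\Psi\|_\infty$ so that $\mathcal{A}_B$ has no eigenvalue $\lambda$ with $\|\Psi\|_\infty<|\lambda|\leq\Lambda$. Then $\ind(\Lambda)$ and $\ind(-\Lambda)$ differ by $N(B,\Psi)$, and $\ind(Q)$ lies between them whenever $\|Q\|\leq\Lambda$.

If $\mathfrak{c}_n$ is irreducible, then $\gr(X,\mathfrak{c}_n)=\ind(Q_n)$, where $\mathcal{A}_B+Q_n$ is the extended Hessian of $\CSD_{\q_n}$ at $\mathfrak{c}_n$. Indeed, the remaining terms of the linearized equations on $X$ are compact. The Hessian of the perturbation tends to zero in the operator norm on $L^2$, so $\|Q_n\|\to\|\Psi\|_\infty$. If $\mathfrak{c}_n$ is the first boundary-stable critical point, then $\Psi=0$, and $\gr(X,\mathfrak{c}_n)$ is the sum of the real indices of $d^*+d^+$ and of the perturbed Dirac operator, cf. \cite[Section 1.3]{LL}. It is again of the form $\ind(Q_n)$, with $\|Q_n\|\to0$; here $Q_n$ includes a small constant shift which accounts for the constant functions. In both cases, for large $n$,
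\begin{equation*}
|\gr(X,\mathfrak{c}_n)-I|\leq N(B,\Psi),
\end{equation*}
where $I$ is the average of $\ind(\tau)$ and $\ind(-\tau)$ for a small constant $\tau>0$.

The kernel terms in the Atiyah-Patodi-Singer theorem \cite{APS} cancel in this average, and
\begin{equation*}
I=-\frac{\chi(X)+\sigma(X)}{2}+\frac14\int_X\left(c_1(A)^2-\frac{p_1}{3}\right)\pm\eta(D_B),\qquad
\sigma(X)=\int_X\frac{p_1}{3}\pm\etas.
\end{equation*}
The signs of the eta invariants depend on conventions and will play no role. The sign in the next formula is the important one. Since $c_1(A)=\frac{i}{2\pi}F_{A^t}$, and $F_{A^t}$ restricts to $2db$ on $Y$, Stokes' theorem gives
\begin{equation*}
\int_Xc_1(A)^2=c_1(\spin_X)^2-\frac{1}{\pi^2}\int_Yb\wedge db=c_1(\spin_X)^2+\frac{2}{\pi^2}\,\CSD(B,\Psi),
\end{equation*}
where we used $D_B\Psi=0$. Substituting in \eqref{absgr}, we find
\begin{equation*}
\gr(\mathfrak{c}_n)+\frac{\CSD(B,\Psi)}{2\pi^2}=\big(I-\gr(X,\mathfrak{c}_n)\big)\mp\eta(D_B)\mp\frac{\etas}{4}-\frac12,
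\end{equation*}
and \eqref{limit} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{floerbound}]
Fix $\q$ as in the lemma. Then $|\gr(\fa_0)|<K$, and for $\fa$ irreducible
\begin{equation}\label{signs}
\CSD_\q(\fa)\geq0\ \Longrightarrow\ \gr(\fa)<K,\qquad\qquad
\CSD_\q(\fa)\leq0\ \Longrightarrow\ \gr(\fa)>-K.
\end{equation}

Let $k\geq0$ be the least integer with $\gr(\fa_k)\geq K-1$, so that $\gr(\fa_k)<K+1$. Suppose that the cycle $i(\fa_k)=\fa_k$ is a boundary. By \eqref{complex}, it appears in $\partial^o_s\fa$ for some irreducible $\fa$. Then $\CSD_\q(\fa)\geq0$ and $\gr(\fa)=\gr(\fa_k)+1\geq K$, contradicting \eqref{signs}. Hence $-2h<K+1$.

A non-zero homogeneous element in the image of $i_*$ is a multiple of the class of $i(\fa_k)$ for some $k\in\ZZ$. By \eqref{complex}, each generator appearing in $i(\fa_k)$ is either boundary-stable, or irreducible with $\CSD_\q\leq0$. In both cases its degree is greater than $-K$. Hence $-2h>-K$.

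It remains to bound $t$. Every element of $C^s$ is a cycle in the image of $i$. So each class in the cokernel of $i_*$ is represented by a cycle $z\in C^o$, and its image under $U$ is represented by the cycle $\mathsf{u}z$. If $\mathfrak{b}$ appears in $\mathsf{u}^N\fa$, then $\CSD_\q(\fa)\geq\CSD_\q(\mathfrak{b})$, and \eqref{key} gives
\begin{equation*}
2N=\gr(\fa)-\gr(\mathfrak{b})<2K-\frac{\CSD_\q(\fa)-\CSD_\q(\mathfrak{b})}{2\pi^2}\leq2K.
\end{equation*}
Therefore $\mathsf{u}^N=0$ for all integers $N\geq K$.
\end{proof}

\section{Green's functions and effective eigenvalue counts}\label{green}

From now on $Y=\Gamma\backslash\HH$ is hyperbolic. In sums over conjugacy classes we abbreviate $\ell(\gamma)$, $\ell(\gamma_0)$, $\theta(\gamma)$, $\delta(\gamma)$ to $\ell,\ell_0,\theta,\delta$.

\subsection{Preliminaries on radial kernels}
For $\nu>1$, the kernel of $(\Delta+\nu^2-1)^{-1}$ on functions on $\HH$ is
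\begin{equation*}
R_\nu(r)=\frac{e^{-\nu r}}{4\pi\sinh r},\qquad\text{and}\qquad\int_{\HH}R_\nu=\frac{1}{\nu^2-1}.
\end{equation*}
Here $r$ denotes distance. If $d(x,y)=r$, the average of $R_\nu(d(x,\cdot))$ over the sphere of radius $s$ about $y$ is
\begin{equation}\label{mean}
\frac{1}{2\sinh r\sinh s}\int_{|r-s|}^{r+s}R_\nu(v)\sinh v\,dv=\frac{e^{-\nu|r-s|}-e^{-\nu(r+s)}}{8\pi\nu\sinh r\sinh s}\leq\frac{\sinh\nu s}{\nu\sinh s}\,R_\nu(r),
\end{equation}
with equality for $s\leq r$. Note that $\sinh\nu s\geq\nu\sinh s$. Thus, for a radial kernel $u\geq0$,
\begin{equation}\label{conv}
u\ast R_\nu\leq\widehat u(\nu)R_\nu\quad\text{and}\quad\|u\|_{L^1}\leq\widehat u(\nu),\qquad\text{where}\quad\widehat u(\nu)=\frac{4\pi}{\nu}\int_0^\infty u(s)\sinh s\,\sinh\nu s\,ds.
\end{equation}

A point $x$ at distance $v$ from the axis of $\gamma$ satisfies $\cosh d(x,\gamma x)=\cosh\ell+\frac12\delta^2\sinh^2v$. The tube of radius $v$ about the axis in $\langle\gamma_0\rangle\backslash\HH$ has volume $\pi\ell_0\sinh^2v$. This gives the usual orbital integral: for $f\geq 0$,
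\begin{equation}\label{orbital}
\int_Y\sum_{\gamma'\in[\gamma]}f(d(x,\gamma'x))\,dx=\int_{\langle\gamma_0\rangle\backslash\HH}f(d(x,\gamma x))\,dx=\frac{2\pi\ell_0}{\delta^2}\int_\ell^\infty f(r)\sinh r\,dr.
\end{equation}
In particular,
\begin{equation}\label{Zformula}
\int_Y\sum_{\gamma\neq1}R_\nu(d(x,\gamma x))\,dx=\frac{Z_0(\nu)}{2\nu}.
\end{equation}

\begin{lemma}\label{packing}
If $\inj(Y)\geq\varepsilon$ and $\nu>1$, then
\begin{equation*}
Z_0(\nu)\leq\frac{2\nu}{\nu^2-1}\cdot\frac{3\,\vol(Y)}{4\pi\varepsilon^3}\qquad\text{and}\qquad Z_1(\nu)\leq\frac{Z_0(\nu)}{2\varepsilon}.
\end{equation*}
\end{lemma}

\begin{proof}
The open balls of radius $\varepsilon$ about the points $\gamma x$ are disjoint, and each has volume at least $4\pi\varepsilon^3/3$. For $\gamma\neq1$, the equality case of \eqref{mean} shows that $R_\nu(d(x,\gamma x))$ is at most the average of $R_\nu(d(x,\cdot))$ over the ball about $\gamma x$. Summing over $\gamma$ bounds the integrand in \eqref{Zformula} by $3/(4\pi\varepsilon^3(\nu^2-1))$. The second inequality holds because $\ell\geq2\varepsilon$.
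\end{proof}

\subsection{Counting eigenvalues}
All of our eigenvalue sums will be compared with the function
\begin{equation*}
W(\lambda)=\frac{1}{(1+\lambda^2/36)(1+\lambda^2/144)}=48\left(\frac{1}{\lambda^2+36}-\frac{1}{\lambda^2+144}\right),
\end{equation*}
and bounded in terms of
\begin{equation*}
\omega=23.25\,\vol(Y)+4.12\,Z_0(5).
\end{equation*}

\begin{lemma}\label{count}
Let $H=\nabla^*\nabla+\mathcal{R}$ be a non-negative operator on a bundle of rank $k$ over $Y$, where $\nabla$ is a metric connection and $\mathcal{R}\geq-3$ is a self-adjoint endomorphism. Then $\Tr W(\sqrt H)\leq k\omega$.
\end{lemma}

\begin{proof}
Kato's inequality gives $\Tr e^{-sH}\leq ke^{3s}\Tr e^{-s\Delta}$, where $\Delta$ acts on functions \cite{HSU}. Integrate this against $48(e^{-36s}-e^{-144s})$. With $\nu_1=\sqrt{34}$ and $\nu_2=\sqrt{142}$, we get from \eqref{Zformula} that
\begin{align*}
\Tr W(\sqrt H)&\leq48k\Tr\left((\Delta+\nu_1^2-1)^{-1}-(\Delta+\nu_2^2-1)^{-1}\right)\\
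&=48k\left(\frac{\nu_2-\nu_1}{4\pi}\,\vol(Y)+\frac{Z_0(\nu_1)}{2\nu_1}-\frac{Z_0(\nu_2)}{2\nu_2}\right).
\end{align*}
Now $12(\nu_2-\nu_1)/\pi<23.25$, $24/\nu_1<4.12$ and $Z_0(\nu_1)\leq Z_0(5)$.
\end{proof}

The lemma applies to the Hodge Laplacian on functions and on $1$-forms, since $\mathrm{Ric}=-2$. For a solution $(B,\Psi)$ it also applies to $D_B^2=\nabla_B^*\nabla_B-\frac32+\rho(db)$, by \eqref{apriori}, and hence to $\mathcal{A}_B^2$. As $W\geq576/637$ on $[-\sqrt3,\sqrt3]$, we obtain
\begin{equation}\label{Nbound}
N(B,\Psi)\leq\frac{637}{576}\cdot8\omega\leq8.85\,\omega.
\end{equation}

\subsection{Bounds on $\etas$}
Let $t_n$ be the eigenvalues of $\ast d$ on coexact $1$-forms. The formula of \cite[Section 4.3]{LL}, with test function $e^{-x^2/2}$ and splitting point $L=1/\sqrt{12}$, reads
\begin{equation*}
\etas=\sum_n\sgn(t_n)\operatorname{erfc}\left(\frac{|t_n|}{\sqrt{24}}\right)-\frac2\pi\sum_{[\gamma]\neq1}\frac{\ell_0}{\delta^2}\cdot\frac{\sin\theta}{\ell}\,e^{-6\ell^2}.
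\end{equation*}
We have $\operatorname{erfc}(|\lambda|/\sqrt{24})\leq e^{-\lambda^2/24}\leq W(\lambda)$. Moreover $|\sin\theta|\leq2|\sin(\theta/2)|$ and $e^{-6\ell^2}\leq e^{25/24}e^{-5\ell}$. Since $\frac4\pi e^{25/24}<4$, Lemma \ref{count} for $1$-forms gives
\begin{equation}\label{signbound}
|\etas|\leq3\omega+4Z_1(5).
\end{equation}

\section{The Dirac eta invariant via the resolvent}\label{dirac}

This section proves the following estimate, in which the size of $b$ itself does not appear.

\begin{prop}\label{diracbound}
If $B=B_0+b$ satisfies $|db|\leq\frac32$ pointwise, then
\begin{equation*}
|\eta(D_B)|\leq2\omega+1.2\,\vol(Y)+8Z_0(3)+3.2\,Z_1(5).
\end{equation*}
\end{prop}

\subsection{An integral formula for $\eta$}
The resolvent of $D_B$ is not of trace class, so we use a combination of resolvents. Put $(a_1,a_2,a_3)=(\frac52,-4,\frac32)$, so that $\sum a_j=0$, and for $\mu>0$ define
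\begin{equation*}
\phi_\mu(\lambda)=\sum_{j=1}^3a_j\operatorname{Re}\frac{1}{\lambda-ij\mu}=\frac{60\mu^4\lambda}{(\lambda^2+\mu^2)(\lambda^2+4\mu^2)(\lambda^2+9\mu^2)}.
\end{equation*}
Then $\phi_\mu(D_B)$ is a pseudodifferential operator of order $-5$. It has a continuous kernel, and its trace is computed by integrating over the diagonal.

\begin{lemma}\label{etaformula}
If $\Tr\phi_\mu(D_B)=O(\mu^{-2})$ as $\mu\to\infty$, then
\begin{equation*}
|\eta(D_B)|\leq\Tr W(D_B)+\frac2\pi\int_6^\infty|\Tr\phi_\mu(D_B)|\,d\mu.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Pi(u)=(u^2+1)(u^2+4)(u^2+9)$ and $c(s)=60\int_0^\infty u^s\,du/\Pi(u)$. The function $c$ is holomorphic for $-1<\operatorname{Re}s<5$, and $c(0)=\frac\pi2\sum a_j/j=\frac\pi2$. The substitution $\mu=|\lambda|/u$ shows that, for $3<\operatorname{Re}s<5$,
\begin{equation*}
c(s)\sum_{\lambda\neq0}\frac{\sgn(\lambda)}{|\lambda|^s}=\int_0^\infty\mu^{-s}\Tr\phi_\mu(D_B)\,d\mu,
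\end{equation*}
where $\lambda$ runs over the spectrum of $D_B$. The trace is $O(\mu^4)$ at zero and $O(\mu^{-2})$ at infinity, so the right side is holomorphic for $-1<\operatorname{Re}s<5$. Evaluating at $s=0$ and splitting the integral at $\mu=6$, we get
\begin{equation*}
\eta(D_B)=\sum_{\lambda\neq0}\sgn(\lambda)F\left(\frac{|\lambda|}{6}\right)+\frac2\pi\int_6^\infty\Tr\phi_\mu(D_B)\,d\mu,\qquad F(x)=\frac{120}{\pi}\int_x^\infty\frac{du}{\Pi(u)}.
\end{equation*}

It remains to check that $F(x)\leq W(6x)=4/((x^2+1)(x^2+4))$ for $x\geq0$. The difference $W(6x)-F(x)$ vanishes at $0$ and at $\infty$, and its derivative is
\begin{equation*}
\frac{8}{\Pi(x)}\left(\frac{15}{\pi}-p(x)\right),\qquad p(x)=2x+\frac{8x}{x^2+1}+\frac{5x}{x^2+4}.
\end{equation*}
The function $p$ increases on $[0,1]$ from $p(0)=0$, and for $x\geq1$ we have $p(x)\geq2x+4/x\geq4\sqrt2>15/\pi$. So the derivative changes sign exactly once, from positive to negative.
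\end{proof}

\subsection{A gauge invariant parametrix}
Pull back $S$ and $B$ to $\HH$. For $x\neq y$, let $r=d(x,y)$, let $e$ be the unit vector at $x$ pointing away from $y$, and let $P(x,y)\colon S_y\to S_x$ be $B$-parallel transport along the geodesic. Define
\begin{equation}\label{G}
G_\mu(x,y)=R_\mu(r)\left[i\left(\mu+\tfrac12\tanh\tfrac r2\right)-\left(\mu+\tfrac12\coth\tfrac r2\right)\rho(e)\right]P(x,y).
\end{equation}

\begin{lemma}\label{parametrix}
As distributions in $x$, we have $(D_B-i\mu)G_\mu(x,y)=\delta_y+T_\mu(x,y)$, where
\begin{equation*}
T_\mu(x,y)=\rho(b_y(x))\,G_\mu(x,y)
\end{equation*}
and $b_y$ is an imaginary $1$-form with $|b_y|\leq\frac32\tanh\frac r2$.
\end{lemma}

\begin{proof}
On $\HH$, the bundle $S$ is the tensor product of the spin bundle and a line bundle with curvature $db$. Trivialize the latter by radial parallel transport from $y$. Then $D_B=D+\rho(b_y)$, where $D$ is the spin Dirac operator, and $P$ becomes parallel transport in the spin bundle. The form $b_y$ vanishes on $e$. Integrating the curvature against a normal Jacobi field gives $|b_y|\sinh r\leq\frac32\int_0^r\sinh s\,ds$, which is the stated bound.

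We must show that $(D-i\mu)G_\mu=\delta_y$. Let $\psi$ be a spinor which is radially parallel from $y$. Integrating the spin curvature in the same way gives $\nabla_\xi\psi=-\frac12\tanh(\frac r2)\rho(\xi)\rho(e)\psi$ for $\xi\perp e$. Hence, for functions $u,v$ of $r$,
\begin{equation*}
D\big(u\psi+v\rho(e)\psi\big)=\left(u'+u\tanh\tfrac r2\right)\rho(e)\psi-\left(v'+v\coth\tfrac r2\right)\psi.
\end{equation*}
For $u=iR_\mu(\mu+\frac12\tanh\frac r2)$ and $v=-R_\mu(\mu+\frac12\coth\frac r2)$, direct differentiation gives
\begin{equation*}
u'+u\tanh\tfrac r2=i\mu v,\qquad v'+v\coth\tfrac r2=-i\mu u.
\end{equation*}
So $(D-i\mu)G_\mu=0$ away from $y$, and the singularity $v\sim-1/(4\pi r^2)$ produces $\delta_y$.
\end{proof}

Assume from now on that $\mu\geq6$. Since $\tanh\frac r2\coth r\leq1$, the operator norms of these kernels satisfy
\begin{equation*}
|G_\mu|\leq g:=(2\mu+\coth r)R_\mu,\qquad|T_\mu|\leq f:=\tfrac32(1+\mu r)R_\mu.
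\end{equation*}
Using $\coth r\leq1+1/r$ and $(1+x)e^{-x/2}\leq2e^{-1/2}$, we compute
\begin{gather*}
\widehat g(\mu/2)\leq\frac{4(2\mu+1)}{3\mu^2}+\frac{\log3}{\mu}\leq\frac4\mu,\qquad
\widehat f(\mu/2)=\frac{22}{3\mu^2}\leq0.21,\\
f\leq1.82\,R_{\mu/2},\qquad\|f\|_{L^2}^2=\frac{45}{64\pi\mu}.
\end{gather*}
Write $G_\mu T_\mu^k$ for the composition of kernels on $\HH$. By \eqref{conv}, and by the inequality $f\ast f\leq\|f\|^2_{L^2}$, we have
\begin{align}
\sum_{k\geq1}|G_\mu T_\mu^k|&\leq\frac4\mu\cdot\frac{1.82}{0.79}\,R_{\mu/2}\leq\frac{10}{\mu}\,R_{\mu/2},\label{first}\\
\sum_{k\geq2}|G_\mu T_\mu^k|&\leq\frac4\mu\cdot\frac{1}{0.79}\cdot\frac{45}{64\pi\mu}\leq\frac{3}{2\mu^2}.\label{second}
\end{align}

The kernels $G_\mu$ and $T_\mu$ are $\Gamma$-equivariant, so they define operators on $Y$. By the Schur test, $T_\mu$ has norm at most $0.21$ on $L^2(Y;S)$. Therefore $(D_B-i\mu)^{-1}=G_\mu(1+T_\mu)^{-1}$, and this operator has kernel
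\begin{equation}\label{series}
\sum_{\gamma\in\Gamma}\sum_{k\geq0}(-1)^k(G_\mu T_\mu^k)(x,\gamma y),
\end{equation}
where the fibers of $S$ at $y$ and $\gamma y$ are identified by the covering action.

\subsection{Estimating the trace}

\begin{lemma}\label{trace}
For $\mu\geq6$ we have $|\Tr\phi_\mu(D_B)|\leq\sum_{j=1}^3|a_j|\,\Xi(j\mu)$, where
\begin{equation*}
\Xi(\mu)=\sum_{[\gamma]\neq1}\frac{\ell_0}{\delta^2}\,|\sin(\theta/2)|\,e^{-\mu\ell}+\frac{3\,\vol(Y)+20Z_0(3)}{\mu^2}.
\end{equation*}
\end{lemma}

\begin{proof}
The operator $\phi_\mu(D_B)$ is the self-adjoint part of $\sum a_j(D_B-ij\mu)^{-1}$. Its kernel $\Phi$ is continuous, so $\tr\Phi(x,x)$ is the limit of $\tr(\Phi(x,y)P(y,x))$ as $y\to x$. We expand $\Phi$ using \eqref{series}, and bound the contribution of each type of term to this limit. Note that, by \eqref{G},
\begin{equation}\label{selfadj}
\tfrac12\big(G_\mu(x,y)+G_\mu(y,x)^*\big)=-R_\mu(r)\left(\mu+\tfrac12\coth\tfrac r2\right)\rho(e)P(x,y).
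\end{equation}

\smallskip
\textit{The terms with $\gamma=1$ and $k=0$.} These contribute zero by \eqref{selfadj}, as $\rho(e)$ is traceless.

\smallskip
\textit{The terms with $\gamma=1$ and $k=1$.} Consider
\begin{equation*}
\sum_ja_j(G_{j\mu}T_{j\mu})(x,y)=\int_{\HH}\sum_ja_jG_{j\mu}(x,z)T_{j\mu}(z,y)\,dz.
\end{equation*}
Since $\sum a_j=0$, the integrand equals $\sum a_j(G_{j\mu}-G_\mu)T_{j\mu}+G_\mu\sum a_j(T_{j\mu}-T_\mu)$. As $r\to0$, we have $G_\mu=O(r^{-2})$, $G_{j\mu}-G_\mu=O(r^{-1})$, $T_{j\mu}=O(r^{-1})$ and $T_{j\mu}-T_\mu=O(1)$. Thus the integrand is $O(d(x,z)^{-1}d(z,y)^{-1}+d(x,z)^{-2})$ for $z$ in a bounded set, and at infinity it decays faster than the volume grows. It is therefore uniformly integrable, and the integral is continuous in $(x,y)$. By \eqref{G}, the product $G_{j\mu}(z,x)G_{j\mu}(x,z)$ is a scalar. Hence, for $y=x$,
\begin{equation*}
\tr\big(G_{j\mu}(x,z)T_{j\mu}(z,x)\big)=\tr\big(\rho(b_x(z))G_{j\mu}(z,x)G_{j\mu}(x,z)\big)=0.
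\end{equation*}
So these terms, and their adjoints, also contribute zero.

\smallskip
\textit{The terms with $\gamma=1$ and $k\geq2$.} The bundle $S$ has rank two. By \eqref{second}, the $j$-th resolvent contributes at most $3\,\vol(Y)|a_j|/(j\mu)^2$ after integration over $Y$.

\smallskip
\textit{The terms with $\gamma\neq1$ and $k\geq1$.} By \eqref{first} and \eqref{Zformula}, the $j$-th resolvent contributes at most $20Z_0(j\mu/2)|a_j|/(j\mu)^2$, and $Z_0(j\mu/2)\leq Z_0(3)$.

\smallskip
\textit{The terms with $\gamma\neq1$ and $k=0$.} Let $r=d(x,\gamma x)$. We claim that
\begin{equation}\label{holonomy}
\big|\tr\big(\rho(e)P(x,\gamma x)\big)\big|=\frac{2\sinh(\ell/2)\,|\sin(\theta/2)|}{\sinh(r/2)}.
\end{equation}
To see this, choose coordinates in which $x$ has stabilizer $\mathrm{SU}_2$, lift $\gamma$ to $\mathrm{SL}_2(\mathbb{C})$, and write its polar decomposition as
\begin{equation*}
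\gamma=\left(\cosh\tfrac r2+\varsigma\sinh\tfrac r2\right)\upsilon,
\end{equation*}
with $\upsilon\in\mathrm{SU}_2$, and $\varsigma$ traceless and Hermitian with $\varsigma^2=1$. The first factor is the translation along the geodesic from $x$ to $\gamma x$, which acts by parallel transport along that geodesic. Hence $P(x,\gamma x)$, as an endomorphism of $S_x$, equals $\upsilon$ up to a unit scalar, while $\rho(e)=\pm i\varsigma$. As $\tr\upsilon$ is real and $\tr(\varsigma\upsilon)$ is imaginary, $|\operatorname{Im}\tr\gamma|=\sinh(r/2)\,|\tr(\varsigma\upsilon)|$. On the other hand $\tr\gamma=\pm2\cosh((\ell+i\theta)/2)$, and \eqref{holonomy} follows.

By \eqref{selfadj}, \eqref{holonomy} and \eqref{orbital}, the class $[\gamma]$ contributes at most
\begin{equation*}
\frac{\ell_0}{\delta^2}\sinh(\ell/2)\,|\sin(\theta/2)|\int_\ell^\infty\frac{\mu+\frac12\coth\frac r2}{\sinh\frac r2}\,e^{-\mu r}\,dr=\frac{\ell_0}{\delta^2}\,|\sin(\theta/2)|\,e^{-\mu\ell}
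\end{equation*}
for the resolvent at $i\mu$. Indeed, the integrand is the derivative of $-e^{-\mu r}/\sinh(r/2)$. Applying this with $j\mu$ in place of $\mu$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diracbound}]
Lemma \ref{trace} shows that the hypothesis of Lemma \ref{etaformula} holds, and $\Tr W(D_B)\leq2\omega$ by Lemma \ref{count}. Since $\sum|a_j|/j=5$ and $\sum|a_j|/j^2=11/3$,
\begin{equation*}
\frac2\pi\sum_j|a_j|\int_6^\infty\Xi(j\mu)\,d\mu\leq\frac{10}{\pi}Z_1(6)+\frac{11}{9\pi}\big(3\,\vol(Y)+20Z_0(3)\big).
\end{equation*}
This is at most $3.2\,Z_1(5)+1.2\,\vol(Y)+8Z_0(3)$.
\end{proof}

\section{Bounds in terms of volume and injectivity radius}\label{bounds}

\subsection{Proof of Theorem \ref{thm3}}
By \eqref{apriori}, Proposition \ref{diracbound} applies to every solution of \eqref{SW}. Together with \eqref{Nbound} and \eqref{signbound}, it gives
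\begin{align*}
E(B,\Psi)&\leq11.6\,\omega+1.2\,\vol(Y)+8Z_0(3)+4.2\,Z_1(5)+\tfrac12\\
&\leq271\,\vol(Y)+8Z_0(3)+48Z_0(5)+4.2\,Z_1(5)+\tfrac12.
\end{align*}
This is less than $2\kappa(Y)-1$. Apply Proposition \ref{floerbound} with $K=2\kappa(Y)-1$.\qed

\subsection{The contribution of short geodesics}
Lemma \ref{packing} is wasteful when $\varepsilon$ is small, and we now replace it with a sharp estimate. In this subsection, $C$ denotes an effectively computable absolute constant, which may change from line to line.

Let $Y_{<a}$ be the set of points lying on a homotopically non-trivial loop of length less than $a$. For $a\leq0.1$, this is a disjoint union of tubes about the primitive closed geodesics of length less than $a$ \cite{Mey}. Put $a_0=10^{-4}$, and call a primitive closed geodesic $c$ \emph{short} if $\ell(c)<a_0$. Let $\mathcal{T}_c$ be the component of $Y_{<0.1}$ containing $c$.

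\begin{prop}\label{short}
Every short geodesic $c$ satisfies $\vol(\mathcal{T}_c)\geq1/1600$, and
\begin{equation*}
\kappa(Y)\leq C\left(\vol(Y)+\sum_{c\ \mathrm{short}}\sqrt{\frac{\vol(\mathcal{T}_c)}{\ell(c)}}\right).
\end{equation*}
\end{prop}

\begin{proof}
The volume of $Y$ is bounded below by an absolute constant \cite{Mey}, so it is enough to bound $Z_0(3)+Z_1(3)$.

A closed geodesic which is not a multiple of a short one meets $Y\setminus Y_{<a_0}$, and has length at least $a_0$. Choose a maximal $a_0$-separated subset of $Y\setminus Y_{<a_0}$. It has at most $C\,\vol(Y)$ points; fix a lift of each to $\HH$. Any conjugacy class of this kind with length at most $L$ has a representative which moves one of these lifts by at most $L+2a_0$. The orbit of each lift is $a_0$-separated, so there are at most $C\,\vol(Y)e^{2L}$ such classes. Each contributes at most $C(1+\ell)e^{-4\ell}$ to $Z_0(3)+Z_1(3)$, and their total is at most $C\,\vol(Y)$.

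Now let $c$ be short, corresponding to $\gamma_0$ with complex length $\ell_0+i\theta_0$. For $n\geq1$, let $w_n=n\ell_0+i\theta_n$ be the complex length of $\gamma_0^n$, with $\theta_n\in(-\pi,\pi]$, and put $\delta_n=\delta(\gamma_0^n)$. Then
\begin{equation*}
\delta_n\geq n\ell_0,\qquad\delta_n\geq2|\sin(\theta_n/2)|,\qquad\delta_n\geq\tfrac2\pi|w_n|,
\end{equation*}
and $\delta_n\leq2|w_n|$ if $|w_n|\leq1$. By the first two inequalities, the powers $\gamma_0^{\pm n}$ contribute at most $3\sum_n1/(n\delta_n)$ to $Z_0(3)+Z_1(3)$.

The $w_n$ lie in the lattice $\ZZ(\ell_0+i\theta_0)+2\pi i\ZZ$, which has covolume $2\pi\ell_0$. Let $m$ be the length of its shortest non-zero vector. By packing discs of radius $m/2$, there are at most $9R^2/m^2$ lattice points of norm at most $R$, for $R\geq m$. So the $k$-th smallest of the $|w_n|$ is at least $m\sqrt k/3$, and the rearrangement inequality gives
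\begin{equation}\label{dedekind}
\sum_{n\geq1}\frac{1}{n\delta_n}\leq\frac{3\pi}{2m}\sum_{k\geq1}k^{-3/2}\leq\frac Cm.
\end{equation}

By Minkowski's theorem, $m^2\leq8\ell_0$. In particular $m<0.05$, and $m=|w_n|$ for some $n\geq1$. For this $n$, the tube $\mathcal{T}_c$ contains the quotient of $\{x:d(x,\gamma_0^nx)<0.1\}$ by $\langle\gamma_0\rangle$. Hence \eqref{orbital} gives
\begin{equation*}
\vol(\mathcal{T}_c)\geq\frac{2\pi\ell_0}{\delta_n^2}\big(\cosh0.1-\cosh0.05\big)\geq\frac{\ell_0}{200m^2}\geq\frac1{1600}.
\end{equation*}
Thus $1/m\leq(200\,\vol(\mathcal{T}_c)/\ell_0)^{1/2}$, and the result follows from \eqref{dedekind}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
By Theorem \ref{thm3}, it is enough to prove both bounds for $\kappa(Y)$. For a short geodesic we have $\vol(\mathcal{T}_c)^{1/2}\leq40\,\vol(\mathcal{T}_c)$ and $\ell(c)\geq2\varepsilon$. As the tubes are disjoint, Proposition \ref{short} gives $\kappa(Y)\leq CV(1+\varepsilon^{-1/2})$.

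For the second bound, Lemma \ref{packing} gives
\begin{equation*}
4Z_0(3)+24Z_0(5)\leq\frac{39V}{4\pi\varepsilon^3}\leq\frac{3.11V}{\varepsilon^3},\qquad3Z_1(5)\leq\frac{15V}{32\pi\varepsilon^4}\leq\frac{0.15V}{\varepsilon^4}.
\end{equation*}
For $\varepsilon=0.15$ the resulting bound is less than $1353.8V+1$, which is less than $8801$ when $V=6.5$.\qed

\subsection{Proof of Corollary \ref{cor4}}
We use coefficients in $\ZZ/2$ and follow the argument of \cite{Lin}. The difference $\alpha-\gamma$ of Manolescu's correction terms is a homology cobordism invariant. By \cite[Section 2]{Lin}, it satisfies $\alpha-\gamma\leq4t+4$ for every homology sphere, and it equals $2n$ for $\Sigma(2,8n-1,16n-1)$. The K\"unneth formula (\cite{OSprop}, via the isomorphism of \cite{KLT}) shows that $t(Y_1\#Y_2)\leq\max\{t(Y_1),t(Y_2)\}$.

The generating set of $\Theta_{V,\varepsilon}$ is closed under orientation reversal, so every class in this group is represented by a connected sum of generators. Such a sum has $t\leq2\kappa_{V,\varepsilon}$ by Theorem \ref{thm3}, and hence $\alpha-\gamma\leq8\kappa_{V,\varepsilon}+4$. This is less than $2n$ when $n>4\kappa_{V,\varepsilon}+2$. Finally, $\kappa_{V,0.15}\leq1354V+1$.\qed

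\section{Hyperbolic manifolds with large Fr\o yshov invariants}\label{examples}

In this section we prove Theorem \ref{thm2}. The examples $Y_{k,n}$ depend on two parameters. The parameter $n$ describes a Dehn filling and controls the injectivity radius, while $k$ is the degree of a cover and controls the volume. The covers come from the infinite dihedral group, which allows $b_1$ to remain zero; for other uses of dihedral covers of this kind, see \cite{LL26}.

\subsection{The construction}
Let $M=\mathbb{RP}^3\#\mathbb{RP}^3$. This is the quotient of $S^2\times\mathbb{R}$ by the group generated by the involutions $(x,s)\mapsto(-x,-s)$ and $(x,s)\mapsto(-x,2-s)$. For each $k\geq1$, the involutions $(x,s)\mapsto(-x,-s)$ and $(x,s)\mapsto(-x,2k-s)$ generate a subgroup of index $k$. The corresponding cover $M_k$ is again diffeomorphic to $M$.

By a theorem of Myers \cite{Mye} and Thurston's hyperbolization, every homotopy class of loops in a closed oriented three-manifold contains a knot whose complement is hyperbolic of finite volume. Fix such a knot $J\subset M$ which is null-homotopic, and let $V_0$ be the volume of its complement. Let $J'$ be its Seifert push-off. Fix a singular disc with boundary $J'$ meeting $J$ transversely, say in $p$ points, and an even integer $m\geq p+2$.

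For $n\geq2$, let $X_{1,n}$ be obtained from $[0,1]\times M$ by attaching $n$ two-handles. The first is attached along $J$ with framing $-m$. The others are attached along a linear chain of $n-1$ unknots with framing $-2$, the first of which is a meridian of $J$. The attaching circles are null-homotopic, so $\pi_1(X_{1,n})=\pi_1(M)$. The cover $M_k\to M$ therefore extends to a cover $X_{k,n}\to X_{1,n}$. This is a cobordism from $M_k$ to a connected manifold $Y_{k,n}$, which is a $k$-fold cover of $Y_{1,n}$.

\begin{lemma}\label{examplesh}
The manifold $Y_{k,n}$ is a rational homology sphere, and it has a spin structure $\spin$ with $h(Y_{k,n},\spin)\leq\frac14-\frac{kn}{8}$.
\end{lemma}

\begin{proof}
The handles of $X_{1,n}$ are attached along null-homologous knots with even framings. So $X_{1,n}$ is spin, and hence so is $X_{k,n}$. The latter has $kn$ two-handles, attached along the lifts $J_1,\dots,J_k$ of $J$ and along one chain for each lift. Its intersection form is given by the linking matrix, in which the entry corresponding to $J_i$ and $J_j$ is $\mathrm{lk}(J_i',J_j)$ for $i\neq j$, and $\mathrm{lk}(J_i',J_i)-m$ for $i=j$.

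Lifting the singular disc shows that $\sum_j|\mathrm{lk}(J_i',J_j)|\leq p$ for each $i$. As $m\geq p+2$, the row of $J_i$ is strictly diagonally dominant, with negative diagonal entry. The rows of the chains are weakly diagonally dominant, with diagonal entry $-2$, and each chain is connected to some $J_i$. It follows that the matrix is negative definite. In particular, $Y_{k,n}$ is a rational homology sphere.

Fr\o yshov's inequality (\cite{Fro}, \cite[Section 39.1]{KM}) states that a negative definite spin$^c$ cobordism $(X,\spin)$ with $b_1(X)=0$ from a rational homology sphere $Y_-$ to a rational homology sphere $Y_+$ satisfies
\begin{equation*}
h(Y_+,\spin)\leq h(Y_-,\spin)-\frac{b_2(X)+c_1(\spin)^2}{8}.
\end{equation*}
Apply this to a spin structure on $X_{k,n}$. The Fr\o yshov invariants of $\mathbb{RP}^3$ are $\pm\frac18$, so those of $M_k$ are at most $\frac14$.
\end{proof}

\begin{lemma}\label{examplesgeom}
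There are $n_0\geq4$ and $c_0>0$ such that, for all $n\geq n_0$ and $k\geq1$, the manifold $Y_{k,n}$ is hyperbolic with $\vol(Y_{k,n})<kV_0$ and $\inj(Y_{k,n})>c_0/n^2$.
\end{lemma}

\begin{proof}
Passing to a $k$-fold cover multiplies the volume by $k$ and does not decrease the injectivity radius, so we may assume $k=1$. The manifold $Y_{1,n}$ is obtained from $M$ by surgery on $J$ with coefficient
\begin{equation*}
-m+\frac{n-1}{n}=-\frac{(m-1)n+1}{n}.
\end{equation*}
By Thurston's hyperbolic Dehn surgery theorem \cite[Chapter E]{BP}, for large $n$ it is hyperbolic with volume less than $V_0$, and its shortest closed geodesic is the core of the filling. By Neumann and Zagier \cite{NZ}, the core of the $(x,y)$-filling has length asymptotic to $2\pi/Q(x,y)$ as $|x|+|y|\to\infty$, where $Q$ is a positive definite quadratic form determined by the cusp. In our case $|x|,|y|\leq mn$, so the length is at least a constant multiple of $n^{-2}$.
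\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Put $\varepsilon_0=c_0/n_0^2$. Given $V\geq V_0$ and $0<\varepsilon\leq\varepsilon_0$, let
\begin{equation*}
k=\left\lfloor V/V_0\right\rfloor\geq1,\qquad n=\left\lfloor\sqrt{c_0/\varepsilon}\right\rfloor\geq n_0.
\end{equation*}
By Lemma \ref{examplesgeom}, $Y_{k,n}$ is hyperbolic with volume less than $V$ and injectivity radius greater than $\varepsilon$. As $kn\geq4$, Lemma \ref{examplesh} gives
\begin{equation*}
|h(Y_{k,n},\spin)|\geq\frac{kn}{16}\geq\frac{\sqrt{c_0}}{64V_0}\cdot\frac{V}{\sqrt\varepsilon},
\end{equation*}
as required.\qed

\end{document}
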